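\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}

\newtheorem{Theo}{Theorem}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newenvironment{pf}{\noindent{\sc Proof.}}{\hfill$\square$\medskip}
\newcounter{exple}
\newenvironment{exple}{\refstepcounter{exple}\noindent
{\bf Example \arabic{exple}.}}{\medskip}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fs}{\mathfrak s}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fc}{\mathfrak c}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
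\newcommand{\cX}{\mathcal X}
\newcommand{\cC}{\mathcal C}
\newcommand{\cB}{\mathcal B}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{On generic isotropy and the decay of coefficients\\
of homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Abstract}

Let $V$ be an orthogonal module of a complex reductive group $H$.
Benoist and Kobayashi conjectured that the weights of $V$ dominate the
roots of $H$, in the sense of an inequality $\rho_\fh\leq\rho_V$,
exactly when the generic isotropy algebra of $V$ is abelian. We prove
this conjecture without any classification, and we bound
$\rho_\fh-\rho_V$ for every $V$ in terms of the generic isotropy.
Now let $G$ be a split semisimple group over a local field $F$ of
characteristic zero, and let $H$ be any algebraic subgroup. We deduce
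that the best bound for the coefficients of spherical vectors of
$L^2(G(F)/H(F))$ is the spherical function of a flag variety $G/P$,
where $P$ is determined by a generic isotropy group.

\section{Introduction}

Let $F$ be a local field of characteristic zero, $G$ a connected split
semisimple group over $F$, and $H\subset G$ an algebraic subgroup
defined over $F$. The group $\cG=G(F)$ acts unitarily on the space
$L^2(\cX)$ of square-integrable half-densities on $\cX=G(F)/H(F)$. We
ask how fast the coefficients of this representation decay. Here are
two instances of the question:
\begin{itemize}
\item if $G/H$ is symmetric, or more generally spherical, it asks how
far the Plancherel measure of $\cX$ is from being tempered;
\item if $H$ is the intersection of two parabolic subgroups in general
position, it concerns the tensor product of two degenerate principal
series.
\end{itemize}

For a module $V$ of an algebraic group and a cocharacter $\lambda$ of
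this group, put
$$\rho_V(\lambda)=\frac12\sum_\mu|\la\mu,\lambda\ra|,$$
where $\mu$ runs over the weights of $V$ with multiplicities. For real
groups, Benoist and Kobayashi proved that $L^2(\cX)$ is tempered if and
only if $\rho_\fh\leq\rho_{\fg/\fh}$ on the split cocharacters of $H$
\cite{BK1,BK2}. For complex reductive $H$, they then showed that this
inequality holds if and only if the generic isotropy algebra of $H$ in
$\fg/\fh$ is abelian \cite{BK3}. One implication is short. Their proof
of the other rests on a classification, as does its extension to
non-reductive subgroups in \cite{BK4}. They conjectured in \cite{BK3}
that, for semisimple $H$, the equivalence holds with $\fg/\fh$ replaced
by any orthogonal module. As far as we know, this conjecture has
remained open. Our first result proves it (see
Corollary~\ref{cor:BK}):

\begin{Theo}\label{T1}
Let $H$ be a complex reductive group and $V$ an $H$-module with a
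nondegenerate invariant symmetric bilinear form. Then
$\rho_\fh\leq\rho_V$ if and only if the isotropy algebra of a generic
point of $V$ is abelian.
\end{Theo}

In fact Theorem~\ref{th:main} below bounds $\rho_\fh-\rho_V$ whatever
the generic isotropy is. To state what this gives for homogeneous
spaces, we need some more definitions.

Fix a split maximal torus and a Borel subgroup $T\subset B=TU$ of $G$,
with Weyl group $W$. By the local structure theorem (see
Section~\ref{sec:reminders}), there is a unique parabolic subgroup
$P\supset B$, with Levi subgroup $L\supset T$, such that the isotropy
group in $U$ of a generic point of $G/H$ is conjugate in $U$ to
$U\cap L$. Let $\sigma$ and $\sigma_L$ be the half sums of the positive
roots of $G$ and of $L$. For a cocharacter $\lambda$ of $T$, put
$$h_L(\lambda)=\max_{w\in W}\la2\sigma_L,w\lambda\ra ,$$
and extend $h_L$ by conjugation to all cocharacters of $G$. Over an
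algebraic closure of $F$, we obtain (see Corollary~\ref{cor:hom}):

\begin{Theo}\label{T2}
For every cocharacter $\lambda$ of $H$, we have
$\rho_\fh(\lambda)-\rho_{\fg/\fh}(\lambda)\leq h_L(\lambda)$.
\end{Theo}

Let $\cK\subset\cG$ be the standard maximal compact subgroup. Write
$\pi$ and $\pi_P$ for the representations of $\cG$ on $L^2(\cX)$ and
$L^2(G(F)/P(F))$. Let $p(\cX)$ be the infimum of the $p\geq2$ such that
all coefficients of $\cK$-invariant vectors of $\pi$ lie in $L^p(\cG)$.
Theorem~\ref{T2} leads to an exact answer to our question (see
Corollaries~\ref{cor:norm} and~\ref{cor:p}):

\begin{Theo}\label{T3}
For every compactly supported positive bi-$\cK$-invariant measure $f$
on $\cG$, we have $\|\pi(f)\|=\|\pi_P(f)\|$. Moreover,
$$p(\cX)=\frac2{1-\theta},\qquad
\theta=\max_\varpi\frac{h_L(\varpi)}{\la2\sigma,\varpi\ra},$$
where $\varpi$ runs over the fundamental coweights. The representation
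$\pi$ is tempered if and only if $U$ acts generically freely on $G/H$.
\end{Theo}

For $F=\C$, the last assertion is a form of the criterion of
\cite{BK3,BK4}. To our knowledge the first two assertions are new, even
for $F=\C$. Benoist and Liang \cite{BL} express the decay exponent of
a real homogeneous space through the volume growth of $H$, and Harris
and Oshima \cite{HO} relate the asymptotic support of the Plancherel
measure to the moment map. For spherical $G/H$, Sakellaridis and
Venkatesh \cite{SV} conjecture that the spectrum of $\cX$ consists of
representations whose Arthur $\SL_2$ is principal in the dual group of
$L$. Theorem~\ref{T3} does not prove their conjecture. It establishes
the decay that the conjecture predicts, and it does so without assuming
that $G/H$ is spherical.

One step of the method draws on the study of branching cones by Montagard and
Ressayre \cite{MR}. To compute the dimension of a face, they pass to a
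smaller reductive group acting on a slice, built from a quotient
$\hat\fp^u/\fp^u$ of nilradicals, and they read the answer from the
generic isotropy of the slice. In
Section~\ref{sec:choice}, a slice of the same form converts $G/H$ into
an orthogonal module with the required generic isotropy; this
decomposition of $H$ also occurs in \cite{BK2}. In
Section~\ref{sec:reductions}, we treat each edge of the fan of weight
hyperplanes by passing to the slice at a vector killed by that edge.
A convexity property, proved in Section~\ref{sec:convex}, shows that
the edges suffice. Section~\ref{sec:examples} contains examples, and
the analytic estimates are postponed to Section~\ref{sec:aux}.

\section{First properties}

\subsection{Notation}\label{sec:notation}

Lie algebras are denoted by gothic letters. For an algebraic group
$\Gamma$, we write $\Gamma^u$ for its unipotent radical, $\Gamma^\circ$
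for its identity component, $\Xi(\Gamma)$ for its characters and
$\Xi_*(\Gamma)$ for its cocharacters. For a torus $A$ acting on $V$,
the function $\rho_V$ extends to $\Xi_*(A)\otimes\R$, where it is convex
and even. It is additive in exact sequences, and $\rho_{V^*}=\rho_V$.

Let $K$ be a compact connected Lie group and $V$ a real representation
of $K$. For $Y\in\fk$, let $\rho_V(Y)$ be half the sum of the moduli of
the eigenvalues of $Y$ on $V\otimes\C$. The isotropy algebras of the
points of a dense open subset of $V$ are conjugate, and are called
\emph{principal}.

Every orthogonal module of a connected complex reductive group is the
complexification of a real representation of a maximal compact
subgroup. Its generic isotropy algebra is the complexification of the
principal one \cite[\S5]{Sc}. The two definitions of $\rho_V$
correspond through $Y\mapsto iY$. We may therefore work with compact
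groups.

Fix an invariant inner product $(\ ,\ )$ on $\fk$, and use it to view
roots and weights as vectors. Let $\fm$ be the Lie algebra of a closed
subgroup of $K$. Choose a Cartan subalgebra $\ft_\fm$ of $\fm$ and a
system of positive roots, and let $\eta_\fm\in\ft_\fm$ be the sum of
these roots. Put
$$h_\fm(Y)=\max_{k\in K}\,(\eta_\fm,\Ad(k)Y)\qquad(Y\in\fk).$$
This function depends only on the conjugacy class of $\fm$. On a Cartan
subalgebra $\ft\supset\ft_\fm$ of $\fk$, it is the maximum of
$(\eta_\fm,wY)$ over the Weyl group. We have $h_\fm\geq0$ and
$h_\fk=\rho_\fk$, and $h_\fm=0$ if $\fm$ is abelian.

\subsection{Statement of the problem}

We wish to bound the function
$$\delta_{K,V}=\rho_\fk-\rho_V .$$
For $v\in V$, let $K'$ be the identity component of the isotropy group
of $v$. The orthogonal complement $V'$ of $\fk\cdot v$ is a
representation of $K'$, called the \emph{slice} at $v$.

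\begin{lem}\label{lem:slice}
Let $\fm$ be a principal isotropy algebra of $V$.
\begin{enumerate}
\item We have $\delta_{K,V}=\delta_{K',V'}$ on $\fk'$.
\item The principal isotropy algebras of $V'$ are $K$-conjugate to
$\fm$.
\item We have $\delta_{K,V}=\rho_\fm$ on $\fm$.
\end{enumerate}
\end{lem}

\begin{pf}
As a $K'$-module, $V\simeq\fk/\fk'\oplus V'$, which gives 1. By the
slice theorem \cite{Br}, a neighbourhood of $K\cdot v$ is isomorphic to
$K\times_{K_v}V'$, which gives 2. If $\fk'=\fm$, then 2 shows that $K'$
acts trivially on $V'$. So 3 follows from 1.
\end{pf}

By 3, the inequality $\delta_{K,V}\leq0$ forces $\fm$ to be abelian.
This is the known half of Theorem~\ref{T1}. The problem is to control
$\delta_{K,V}$ outside the conjugates of $\fm$.

\subsection{Relation with spherical functions}\label{sec:spherical}

We return to the local field $F$, with its normalized absolute value.
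Fix $z\in F$ with $q=|z|>1$. For $\lambda\in\Xi_*(T)$, put
$a_\lambda=\lambda(z)$, and let $|\lambda|$ be a $W$-invariant Euclidean
norm. The letters $C$ and $d$ denote positive constants, which may
change from line to line.

Write $g\in\cK\,t(g)\,U(F)$ for the Iwasawa decomposition. For
$\nu\in\Xi(T)\otimes\R$, and for a compactly supported
bi-$\cK$-invariant measure $f$, put
$$\omega_\nu(g)=\int_\cK|t(gk)^{\nu-\sigma}|\,dk,\qquad
\hat f(\nu)=\int_\cG\omega_\nu\,df .$$
Let $f^*$ be the image of $f$ under inversion. We use the following
classical facts; see \cite{GV} for archimedean $F$ and \cite{Ma,Wa}
otherwise.

\begin{itemize}
\item[(S1)] The map $f\mapsto\hat f(\nu)$ is multiplicative,
$\hat f(w\nu)=\hat f(\nu)$, and $\widehat{f^*}(\nu)=\hat f(-\nu)$. If
$f$ is a continuous function, then
$$\hat f(\nu)=\int_{T(F)}\int_{U(F)}f(tu)\,|t^{\nu+\sigma}|\,du\,dt .$$
\item[(S2)] If $\Omega$ is a large enough compact bi-$\cK$-invariant
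set, the cells $\cC_\lambda=\Omega a_\lambda\Omega$ cover $\cG$. We have
$\cC_{w\lambda}=\cC_\lambda$ and
$\vol(\cC_\lambda)\asymp q^{\rho_\fg(\lambda)}$.
\item[(S3)] For $\nu$ in a bounded set and $g\in\cC_\lambda$,
$$C^{-1}\leq\omega_\nu(g)\,
q^{\rho_\fg(\lambda)/2-\max_w\la w\nu,\lambda\ra}
\leq C(1+|\lambda|)^d .$$
\end{itemize}

Let $w_L$ be the longest element of the Weyl group of $L$. Since
$w_L\sigma_L=-\sigma_L$, we have
$\widehat{f^*}(\sigma_L)=\hat f(\sigma_L)$. The $\cK$-invariant vectors
of $\pi_P$ form a line, whose normalized coefficient is
$\omega_{\sigma_L}$. Hence
\begin{equation}\label{eq:piP}
\|\pi_P(f)\|=\hat f(\sigma_L)\qquad\text{for }f\geq0 .
\end{equation}

Finally, let $\|g\|$ be the larger of the operator norms of $g$ and
$g^{-1}$ in a faithful representation of $G$ with a $\cK$-invariant
norm. This function is submultiplicative and bi-$\cK$-invariant, and
$1+\log\|g\|\asymp1+|\lambda|$ on $\cC_\lambda$.

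\section{Convexity on a maximal torus}\label{sec:convex}

Let $K$, $\fm$ and $\ft\supset\ft_\fm$ be as in
Section~\ref{sec:notation}, and put $\eta=\eta_\fm$. Choose the simple
roots of $\fk$ so that $\eta$ is dominant. For a root $\gamma$, put
$\gamma^\vee=2\gamma/(\gamma,\gamma)$. The next lemma is a variant of
Dynkin's theorem that the labels of an $\mathfrak{sl}_2$-triple are at
most $2$.

\begin{lem}\label{lem:labels}
For every simple root $\alpha$ of $\fk$, we have
$(\eta,\alpha^\vee)\leq2$.
\end{lem}

\begin{pf}
Let $\Theta$ be the set of roots of $\fk$ whose orthogonal projection on
$\ft_\fm$ is a simple root of $\fm$. If $\gamma\in\Theta$ projects to
$\beta$, then
$$0<(\beta,\beta)=(\eta,\beta)=(\eta,\gamma)
\quad\text{and}\quad(\beta,\beta)\leq(\gamma,\gamma).$$
So $\gamma$ is positive and $(\eta,\gamma^\vee)\leq2$. Let $\Pi$ be the
set of simple roots occurring in some element of $\Theta$. The coroot
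$\gamma^\vee$ is a combination, with positive integer coefficients, of
the $\alpha^\vee$ for which $\alpha$ occurs in $\gamma$. Since $\eta$ is
dominant, $(\eta,\alpha^\vee)\leq2$ for all $\alpha\in\Pi$.

Let $\beta$ be a simple root of $\fm$. Root vectors of $\fm\otimes\C$
for $\pm\beta$ are sums of root vectors of $\fk\otimes\C$ for roots
$\pm\gamma$ with $\gamma\in\Theta$. Their bracket is a nonzero multiple
of $\beta$, and its component in $\ft\otimes\C$ is a combination of
these $\gamma$. So $\beta$ lies in the span of $\Pi$, and therefore so
does $\eta$. Being dominant, $\eta$ is a nonnegative combination of
$\Pi$. Distinct simple roots have nonpositive inner product, so
$(\eta,\alpha^\vee)\leq0$ for $\alpha\notin\Pi$.
\end{pf}

\begin{prop}\label{prop:convex}
The function $\rho_\fk-h_\fm$ is convex on $\ft$.
\end{prop}

\begin{pf}
This function is invariant under the Weyl group. On the dominant
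chamber it equals $(\xi,\cdot)$, where $\xi$ is the sum of the positive
roots of $\fk$ minus $\eta$. By Lemma~\ref{lem:labels}, $\xi$ is
dominant. So the function is $Y\mapsto\max_w(\xi,wY)$.
\end{pf}

\section{Choice of $Q$ and $R$}\label{sec:choice}

In this section the base field is $\C$. We attach an orthogonal module
to an arbitrary algebraic subgroup $H\subset G$.

By \cite{BT}, there is a parabolic subgroup $Q\supset H$ with
$H^u\subset Q^u$. By \cite{Mo}, there are Levi decompositions
$H=H^u\rtimes S$ and $Q=Q^u\rtimes R$ with $S\subset R$, and every
cocharacter of $H$ is conjugate to a cocharacter of $S$. Let $Q^-$ be
the parabolic subgroup opposite to $Q$ that contains $R$. Replacing $H$
by a conjugate, we may assume that $T\subset R$ and $B\subset Q^-$. Put
$$N=\fq^u/\fh^u,\qquad X_0=R\times_SN,\qquad
V=\fr/\fs\oplus N\oplus N^* .$$
The $R$-variety $X_0$ is smooth, irreducible and affine.

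Choose a maximal compact subgroup $K$ of $S^\circ$, a maximal compact
subgroup $K_G\supset K$ of $G$, and an invariant inner product on
$\fk_G$. Its complexification is nondegenerate on $\fs$ and on $\fr$.
Hence $V$ is an orthogonal $S$-module.

\begin{prop}\label{prop:model}
\begin{enumerate}
\item On the cocharacters of $S$, we have
$\rho_\fh-\rho_{\fg/\fh}=\rho_\fs-\rho_V$.
\item The variety $G/H$ has a $Q^-$-stable open subset isomorphic to
$(Q^-)^u\times X_0$.
\item The cotangent bundle of $X_0$ is $R$-isomorphic to $R\times_SV$.
\end{enumerate}
\end{prop}

\begin{pf}
We have $\rho_\fg=\rho_\fr+2\rho_{\fq^u}$ and
$\rho_\fh=\rho_\fs+\rho_{\fh^u}$. So
$$\rho_\fh-\rho_{\fg/\fh}=2\rho_\fh-\rho_\fg
=\rho_\fs-\rho_{\fr/\fs}-2\rho_N ,$$
which is 1. The open Bruhat cell $(Q^-)^uQ$ gives an open subset
$(Q^-)^u\times Q/H$ of $G/H$. As an $R$-variety,
$Q/H=R\times_S(Q^u/H^u)$. By Lemma~\ref{lem:unip} below, $Q^u/H^u$ is
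$S$-isomorphic to $N$. This gives 2. Finally, an $S$-stable complement
of $\fs$ in $\fr$ identifies the restriction of $T^*X_0$ to the fibre
$N$ with $N\times((\fr/\fs)^*\oplus N^*)$. This gives 3.
\end{pf}

\section{Reductions}\label{sec:reductions}

\subsection{Reminders}\label{sec:reminders}

The next two lemmas hold for any connected reductive group $G$ over an
algebraically closed field of characteristic zero. The first is the
local structure theorem, which goes back to \cite{BLV}.

\begin{lem}\label{lem:LST}
Let $X$ be an irreducible $G$-variety. There are a parabolic subgroup
$P\supset B$, with Levi subgroup $L\supset T$, and an $L$-stable locally
closed subvariety $Z\subset X$, such that $P^u\times Z\to X$ is an open
immersion and $[L,L]$ acts trivially on $Z$.
\end{lem}

\begin{pf}
See \cite[\S2]{K2} or \cite[\S4]{Ti}.
\end{pf}

For $u\in P^u$ and $x\in Z$, the isotropy group of $ux$ in $U$ is
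$u(U\cap L)u^{-1}$. Its image in $U/[U,U]$ determines the simple roots
of $L$. So $P$ and $L$ are unique, and we write $L=L(X)$.

\begin{lem}[Knop]\label{lem:knop}
If $X$ is smooth and affine, the isotropy group of a generic point of
$T^*X$ is conjugate to a subgroup of $L=L(X)$ containing $[L,L]$.
\end{lem}

\begin{pf}
See \cite[\S8]{K1} or \cite[\S8]{Ti}.
\end{pf}

\subsection{Orthogonal modules}

\begin{theo}\label{th:main}
Let $K$ be a compact connected Lie group and $V$ a real representation
of $K$, with principal isotropy algebra $\fm$. Then
$$\rho_\fk(Y)-\rho_V(Y)\leq h_\fm(Y)\qquad\text{for all }Y\in\fk .$$
\end{theo}

\begin{pf}
We argue by induction on $\dim K$. Put $e=h_\fm-\delta_{K,V}$; we must
show that $e\geq0$.

Write $\fk=\fk_0\oplus\fk_1$, where $\fk_0$ is the ideal acting
trivially on $V$ and $\fk_1$ is its orthogonal complement. Then
$\fm=\fk_0\oplus\fm_1$ with $\fm_1\subset\fk_1$. The component
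$Y_0\in\fk_0$ of $Y$ contributes $\rho_{\fk_0}(Y_0)$ to both $h_\fm$ and
$\delta_{K,V}$. If $\fk_0\neq0$, we conclude by applying the induction
hypothesis to the image of $K$ in $\mathrm{GL}(V)$. So assume that
$\fk_0=0$.

If $K$ is a torus, then $\rho_\fk=0$ and there is nothing to prove.
Suppose that $\fk=\mathfrak{su}_2$, and normalize $Y$ so that the roots
take the values $\pm2$. Then $\rho_\fk(Y)=2$. If $V\otimes\C$ has an
irreducible summand of dimension at least $3$, then $\rho_V(Y)\geq2$.
Otherwise it has a summand of dimension $2$. This summand is symplectic
and $V$ is real, so it occurs at least twice, and again
$\rho_V(Y)\geq2$.

Suppose now that $K$ has rank at least $2$. Since $e$ is invariant under
conjugation, it suffices to consider it on $\ft$. The kernels of the
nonzero weights of $V$ cut $\ft$ into closed polyhedral cones. These
cones contain no line, because $\fk_0=0$. On each of them $\rho_V$ is
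linear, so that
$$e=\rho_V-(\rho_\fk-h_\fm)$$
is concave by Proposition~\ref{prop:convex}. As $e$ is positively
homogeneous, it is enough to show that $e(Y)\geq0$ when $Y$ spans an
edge of one of the cones.

Since $\dim\ft\geq2$, such a $Y$ lies in the kernel of a nonzero weight
$\mu$. Let $v\neq0$ be a vector of $V$ in the sum of the weight spaces
for $\mu$ and $-\mu$. It is killed by $Y$ but not by $\ft$. Let
$(K',V')$ be the slice at $v$, with principal isotropy algebra $\fm'$.
Then $Y\in\fk'$ and $\dim K'<\dim K$. Equip $\fk'$ with the restricted
inner product. By Lemma~\ref{lem:slice} and the induction hypothesis,
$$\delta_{K,V}(Y)=\delta_{K',V'}(Y)
\leq\max_{k\in K'}\,(\eta_{\fm'},\Ad(k)Y)\leq h_\fm(Y).$$
The last inequality holds because $\eta_{\fm'}$ is $K$-conjugate to
$\eta_\fm$.
\end{pf}

\begin{cor}\label{cor:BK}
We have $\rho_\fk\leq\rho_V$ if and only if $\fm$ is abelian.
\end{cor}

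\begin{pf}
If $\fm$ is abelian, then $h_\fm=0$ and Theorem~\ref{th:main} applies.
The converse follows from assertion 3 of Lemma~\ref{lem:slice}.
\end{pf}

By Section~\ref{sec:notation}, this proves Theorem~\ref{T1}.

\subsection{Homogeneous spaces}

From now on $L=L(G/H)$.

\begin{cor}\label{cor:hom}
For every cocharacter $\lambda$ of $H$, we have
$2\rho_\fh(\lambda)-\rho_\fg(\lambda)\leq h_L(\lambda)$.
\end{cor}

\begin{pf}
An algebraic closure of $F$ is isomorphic to $\C$, so we may use
Section~\ref{sec:choice}. Apply Lemma~\ref{lem:LST} to the $R$-variety
$X_0$ and to the Borel subgroup $B\cap R$. We get a parabolic subgroup
$P_0$ of $R$ and a subvariety $Z$. By assertion 2 of
Proposition~\ref{prop:model}, the parabolic subgroup $(Q^-)^uP_0$ of $G$
and the same $Z$ satisfy Lemma~\ref{lem:LST} for $G/H$. Hence
$L(X_0)=L$.

Let $\fm\subset\fk$ be a principal isotropy algebra for the real form of
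$V$. By assertion 3 of Proposition~\ref{prop:model} and
Lemma~\ref{lem:knop}, the algebra $[\fm,\fm]\otimes\C$ is conjugate in
$G$ to $[\fl,\fl]$. The centre of $\fl$ is orthogonal to $[\fl,\fl]$ and
is killed by $\sigma_L$. So $\eta_\fm$ corresponds, up to conjugation in
$G$, to the vector dual to $2\sigma_L$. Therefore, if $Y\in\fk$
corresponds to the cocharacter $\lambda$ of $S$,
$$h_\fm(Y)\leq\max_{k\in K_G}\,(\eta_\fm,\Ad(k)Y)=h_L(\lambda).$$
We conclude by Theorem~\ref{th:main} and assertion 1 of
Proposition~\ref{prop:model}.
\end{pf}

We now use two estimates, Propositions~\ref{prop:upper}
and~\ref{prop:lower} of Section~\ref{sec:aux}. For
$\lambda\in\Xi_*(T)$, let $\lambda^c$ be the orthogonal projection of
$\lambda$ on the space annihilated by the roots of $L$.

\begin{cor}\label{cor:norm}
For every compactly supported positive bi-$\cK$-invariant measure $f$,
we have $\|\pi(f)\|=\hat f(\sigma_L)=\|\pi_P(f)\|$. In particular, for
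every $g\in\cG$,
$$\sup|\la\pi(g)v,v'\ra|=\omega_{\sigma_L}(g),$$
where the supremum is over $\cK$-invariant unit vectors $v,v'$ of
$L^2(\cX)$.
\end{cor}

\begin{pf}
By Proposition~\ref{prop:upper} and \eqref{eq:piP}, it remains to show
that $\|\pi(f)\|\geq\hat f(\sigma_L)$. Assume $f\neq0$. Let $f_n$ be the
$n$-th convolution power of $f^**f$, and put
$b(\nu)=\hat f(\nu)\hat f(-\nu)$. Then $\hat f_n=b^n$.

The support of $f_n$ only meets cells $\cC_\lambda$ with
$|\lambda|\leq Cn$. By (S2) and the upper bound in (S3), there is
$\lambda_n$ such that
\begin{equation}\label{eq:mass}
f_n(\cC_{\lambda_n})\,
q^{\la\sigma_L,\lambda_n\ra-\rho_\fg(\lambda_n)/2}
\geq C^{-1}n^{-d}\,b(\sigma_L)^n .
\end{equation}
Here we have chosen $\lambda_n$ in its $W$-orbit so that
$h_L(\lambda_n)=\la2\sigma_L,\lambda_n\ra$.

Let $\zeta\in\Xi(L)\otimes\R$ with $|\zeta|\leq1$. The lower bound in
(S3), together with \eqref{eq:mass}, gives
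$$b(\sigma_L+\zeta)^n\geq
C^{-1}n^{-d}\,q^{\la\zeta,\lambda_n\ra}\,b(\sigma_L)^n .$$
The function $b$ is smooth, positive, even and $W$-invariant, and
$-w_L(\sigma_L+\zeta)=\sigma_L-\zeta$. So $b(\sigma_L+\zeta)$ is even in
$\zeta$, and $b(\sigma_L+\zeta)\leq b(\sigma_L)e^{C|\zeta|^2}$. Letting
$\zeta$ run over the sphere of radius $n^{-1/2}$, we get
$|\lambda_n^c|=O(\sqrt n\log n)$.

Let $v_0$ be the vector given by Proposition~\ref{prop:lower}. Its
coefficient is nonnegative, so \eqref{eq:mass} yields
$$\|\pi(f)\|^{2n}\|v_0\|^2\geq\la\pi(f_n)v_0,v_0\ra
\geq e^{-o(n)}\,b(\sigma_L)^n .$$
Since $b(\sigma_L)=\hat f(\sigma_L)^2$, the first assertion follows. For
the second, take for $f$ the bi-$\cK$-invariant probability measure on
$\cK g\cK$.
\end{pf}

\begin{cor}\label{cor:p}
With $\theta$ as in Theorem~\ref{T3}, we have $p(\cX)=2/(1-\theta)$.
The representation $\pi$ is tempered if and only if $L=T$.
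\end{cor}

\begin{pf}
Both $h_L$ and $\rho_\fg$ are $W$-invariant and linear on the dominant
chamber. So $\theta$ is the maximum of $h_L/\rho_\fg$. By (S2) and (S3),
$\omega_{\sigma_L}\in L^p(\cG)$ as soon as $p(1-\theta)>2$.
Corollary~\ref{cor:norm} then gives $p(\cX)\leq2/(1-\theta)$. This
settles the case $\theta=0$.

Suppose that $\theta>0$. Choose $\lambda\neq0$ in $\Xi_*(T)$ with
$\la2\sigma_L,\lambda\ra=\theta\rho_\fg(\lambda)$, and put
$\lambda'=\lambda-w_L\lambda$. Then $(\lambda')^c=0$. Since $\rho_\fg$
is subadditive, even and $W$-invariant,
$$\la2\sigma_L,\lambda'\ra=2\theta\rho_\fg(\lambda)
\geq\theta\rho_\fg(\lambda').$$
In particular $\lambda'\neq0$. By Proposition~\ref{prop:lower}, the
coefficient of $v_0$ is at least
$C^{-1}q^{-n(1-\theta)\rho_\fg(\lambda')/2}$ on $\cC_{n\lambda'}$. This
cell has volume at least $C^{-1}q^{n\rho_\fg(\lambda')}$. If the
coefficient lies in $L^p$, then $p(1-\theta)\geq2$. This proves the
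formula.

Note that $\theta=0$ if and only if $L=T$. A unitary representation of
$\cG$ is tempered if the coefficients of a dense set of vectors lie in
$L^{2+\varepsilon}$ for all $\varepsilon>0$. Conversely, in a tempered
representation the coefficients of $\cK$-invariant unit vectors are
bounded by $\omega_0$. Both facts are proved in \cite{CHH}. Every
compactly supported continuous half-density is bounded in modulus by a
$\cK$-invariant one. Hence $\pi$ is tempered if and only if $p(\cX)=2$.
\end{pf}

The equality $L=T$ means that $U$ acts generically freely on $G/H$. So
Theorem~\ref{T3} is proved, given the results of Section~\ref{sec:aux}.

\section{Examples}\label{sec:examples}

\begin{exple}
Let $K=\mathrm{Spin}_7$ act on $V=\R^8$, so that $\fm$ has type $G_2$.
On the chamber $y_1\geq y_2\geq y_3\geq0$, we find
$$\delta_{K,V}=\min(3y_1+3y_2+y_3,\ 4y_1+2y_2),\qquad
h_\fm=\tfrac13(10y_1+8y_2+2y_3).$$
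Thus $h_\fm$ is a convex combination of the two linear forms in the
minimum. Equality holds in Theorem~\ref{th:main} on the plane
$y_1=y_2+y_3$, which is a Cartan subalgebra of $\fm$.
\end{exple}

\begin{exple}
Orthogonality cannot be dropped from Theorem~\ref{T1}. The group
$\SL_n$ acts generically freely on the sum $V$ of $n$ copies of $\C^n$.
But for the coweight $(1,0,\dots,0,-1)$, we have $\rho_V=n$ and
$\rho_\fh=2n-2$, so the inequality fails for $n\geq3$.
\end{exple}

\begin{exple}
Let $G=\SL_n$ with $n=a+b$ and $a,b\geq1$, and let $0\leq c\leq b$.
Consider the group $H$ of block matrices
$$\begin{pmatrix}s&x\\0&1_b\end{pmatrix},$$
where $s\in\SL_a$ and the last $b-c$ columns of $x$ vanish. Put
$m=a-b+c$.

\begin{prop}
If $m\leq1$, then $L^2(\cX)$ is tempered. Otherwise
$p(\cX)=2(n-1)/(n-m)$.
\end{prop}

\begin{pf}
Take for $Q$ the parabolic subgroup with blocks of sizes $a$ and $b$.
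Up to trivial summands, $V$ is the sum of $b-c$ copies of
$\C^a\oplus(\C^a)^*$. Its generic isotropy group is $\SL_m$ if $m\geq2$,
and is trivial otherwise. By the proof of Corollary~\ref{cor:hom}, this
group is conjugate to $[L,L]$. For the $k$-th fundamental coweight
$\varpi$, we have $\la2\sigma,\varpi\ra=k(n-k)$. If $m\geq2$, then
$h_L(\varpi)$ equals $k(m-k)$ for $k\leq m/2$, and is constant for
$\lfloor m/2\rfloor\leq k\leq n/2$. Both quantities are unchanged by
$k\mapsto n-k$. So the ratio is largest at $k=1$, and
$\theta=(m-1)/(n-1)$.
\end{pf}
\end{exple}

\begin{exple}
Let $G=\SL_{2n}$ and $H=\mathrm{Sp}_{2n}$, with $n\geq2$. Here
$V=\fg/\fh$ has generic isotropy algebra $\mathfrak{sl}_2^n$. So
$2\sigma_L$ is conjugate to $(1,\dots,1,-1,\dots,-1)$. The ratio
defining $\theta$ is largest at the middle coweight, where it equals
$1/n$. Hence $p(\cX)=2n/(n-1)$ over every $F$.
\end{exple}

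\section{Auxiliary results}\label{sec:aux}

\subsection{}

The first assertion of the following lemma is also used in \cite{MR}.

\begin{lem}\label{lem:unip}
Over a field of characteristic zero, let a reductive group $S$ act on a
unipotent group $U_1$ and preserve a subgroup $U_2$. There is an
$S$-stable complement $\fc$ of $\fu_2$ in $\fu_1$ with the following
properties.
\begin{enumerate}
\item The map $\fc\to U_1/U_2$, $x\mapsto e^xU_2$, is an
$S$-equivariant isomorphism.
\item Suppose that $S$ is a split torus, and that
$\fc=\fc_1\oplus\fc_2$ is the splitting given by a partition of the set
of weights. Then $(x_1,u,x_2)\mapsto e^{x_1}ue^{x_2}$ is an isomorphism
$\fc_1\times U_2\times\fc_2\to U_1$, with Jacobian $1$ in exponential
coordinates.
\end{enumerate}
\end{lem}

\begin{pf}
Let $(\fn^i)$ be the lower central series of $\fu_1$. Choose an
$S$-stable complement $\fc^i$ of $\fn^{i+1}+(\fu_2\cap\fn^i)$ in
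$\fn^i$, and put $\fc=\bigoplus\fc^i$. Each $\fn^i$ is then the direct
sum of its intersections with $\fc$ and $\fu_2$. In case 2, it is the
direct sum of its intersections with $\fc_1$, $\fu_2$ and $\fc_2$.

The logarithm of $e^{x_1}e^ye^{x_2}$ is $x_1+y+x_2$ plus a sum of
brackets. Modulo $\fn^{i+1}$, these brackets depend only on
$x_1+y+x_2$ modulo $\fn^i$. So the map is unitriangular, which proves
2. The same argument shows that $\fc\times U_2\to U_1$ is an
isomorphism, which proves 1.
\end{pf}

\subsection{}

The passage from volume estimates to operator norms in the next proof
is the spectral radius argument of \cite{CHH}.

\begin{prop}\label{prop:upper}
For every compactly supported positive bi-$\cK$-invariant measure $f$,
we have $\|\pi(f)\|\leq\hat f(\sigma_L)$.
\end{prop}

\begin{pf}
Choose a Levi decomposition $H=H^u\rtimes S$ over $F$, and a maximal
split torus $A$ of $S$. The group $AH^u$ is connected, solvable and
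split. After conjugating $H$ by an element of $\cG$, we may therefore
assume that $A\subset T$ and $H^u\subset U$ \cite[\S\S15, 19]{Bo}. By
the Cartan decomposition of $S$, there is a compact set
$\Omega_1\subset S(F)$ such that
$$S(F)=\bigcup_{\lambda\in\Xi_*(A)}\Omega_1a_\lambda\Omega_1,\qquad
\vol(\Omega_1a_\lambda\Omega_1)\leq Cq^{\rho_\fs(\lambda)} .$$

\smallskip\noindent{\it Step 1.}
Let $dh$ be the geometric mean of the left and right Haar measures of
$H(F)$. For $h=su$, it is
$$dh=|\det\Ad(s)_{|\fh^u}|^{1/2}\,ds\,du .$$
The vectors $v_\psi(g)=\int\psi(gh)\,dh$, for $\psi\in C_c(\cG)$, are
dense in $L^2(\cX)$. With $\psi^*(g)=\overline{\psi(g^{-1})}$, they
satisfy \cite{Bl}
$$\la\pi(f_n)v_\psi,v_\psi\ra=\int_{H(F)}(\psi^**f_n*\psi)(h)\,dh .$$
As before, $f_n$ is the $n$-th convolution power of $f^**f$.

Put $\Phi=|\psi^**f_n*\psi|$. Given a compact set
$\Omega_2\subset\cG$, choose a bi-$\cK$-invariant $\psi_1\geq0$ in
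$C_c(\cG)$ with $|\psi(g\gamma)|\leq\psi_1(g)$ for all $g\in\cG$ and
$\gamma\in\Omega_2\cup\Omega_2^{-1}$. Then $\Phi_1=\psi_1^**f_n*\psi_1$
is bi-$\cK$-invariant, and
\begin{equation}\label{eq:thick}
\Phi(\gamma g\gamma')\leq\Phi_1(g)\quad(\gamma,\gamma'\in\Omega_2),
\qquad\hat\Phi_1(\sigma_L)=C\hat f(\sigma_L)^{2n}.
\end{equation}
The set $\Omega_2$ is specified in Step 2. It does not depend on $n$.

\smallskip\noindent{\it Step 2.}
Apply Lemma~\ref{lem:unip} to the torus $A$ and to $H^u\subset U$. Let
$\cB\subset\fc(F)$ be the unit box in a basis of weight vectors, and let
$T_0$ be a compact neighbourhood of $1$ in $T(F)$. Take for $\Omega_2$ a
compact set containing $\Omega_1e^{-\cB}T_0^{-1}$ and
$e^{-\cB}\Omega_1$.

Fix $\lambda\in\Xi_*(A)$ and put $a=a_\lambda$. Let $\fc_1$ be the sum
of the weight spaces of $\fc$ with $\la\mu,\lambda\ra<0$, and let
$\fc_2$ be the sum of the others. Consider $t\in T_0$, $x_1\in\fc_1$
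with $\Ad(a)x_1\in\cB$, and $x_2\in\fc_2\cap\cB$. For $u\in H^u(F)$,
$$au=\big(e^{-\Ad(a)x_1}t^{-1}\big)\,\big(ta\,e^{x_1}ue^{x_2}\big)\,
e^{-x_2}.$$
So \eqref{eq:thick} gives, for $\gamma,\gamma'\in\Omega_1$,
$$\Phi(\gamma au\gamma')\leq\Phi_1(ta\,e^{x_1}ue^{x_2}).$$

We integrate over $t$, $x_1$, $u$ and $x_2$. The allowed $x_1$ form a
set of volume $\asymp q^{m_1}$, where $m_1$ is the sum of the
$|\la\mu,\lambda\ra|$ over the weights of $\fc_1$. By
Lemma~\ref{lem:unip} and (S1), for every $\nu\in W\sigma_L$,
$$q^{m_1}\int_{H^u(F)}\Phi(\gamma au\gamma')\,du
\leq C\int_{T_0}\int_{U(F)}\Phi_1(tau')\,du'\,dt
\leq Cq^{-\la\nu+\sigma,\lambda\ra}\,\hat\Phi_1(\sigma_L).$$
Choose $\nu$ with $\la\nu,\lambda\ra=h_L(\lambda)/2$. Recall that
$2\sigma$ is the sum of the weights of $\fu=\fh^u\oplus\fc$, and that
conjugation by $\gamma'$ changes $du$ by a bounded factor. We obtain,
for all $s\in\Omega_1a\Omega_1$,
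\begin{equation}\label{eq:J}
|\det\Ad(s)_{|\fh^u}|^{1/2}\int_{H^u(F)}\Phi(su)\,du
\leq Cq^{-\rho_\fc(\lambda)-h_L(\lambda)/2}\,\hat f(\sigma_L)^{2n}.
\end{equation}

\smallskip\noindent{\it Step 3.}
Since $\rho_\fc=\frac12\rho_\fg-\rho_{\fh^u}$, Corollary~\ref{cor:hom}
gives
$$\rho_\fs-\rho_\fc-\tfrac12h_L
=\tfrac12(2\rho_\fh-\rho_\fg-h_L)\leq0 .$$
So the integral of the left side of \eqref{eq:J} over
$\Omega_1a_\lambda\Omega_1$ is at most $C\hat f(\sigma_L)^{2n}$,
uniformly in $\lambda$.

This integral vanishes unless $a_\lambda U(F)$ meets the support of
$\Phi_1$. On this support $\|g\|\leq C^n$. An element of
$a_\lambda U(F)$ has the same eigenvalues as $a_\lambda$, so only the
$\lambda$ with $|\lambda|\leq Cn$ contribute. Summing over them, we get
$$\la\pi(f^**f)^nv_\psi,v_\psi\ra\leq Cn^d\,\hat f(\sigma_L)^{2n}.$$
The spectral measure of the positive operator $\pi(f^**f)$ at $v_\psi$
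is therefore supported in $[0,\hat f(\sigma_L)^2]$. The vectors $v_\psi$
are dense, so the proposition follows.
\end{pf}

\subsection{}

\begin{prop}\label{prop:lower}
There is a nonnegative $\cK$-invariant vector $v_0\in L^2(\cX)$ such
that, for all $\lambda\in\Xi_*(T)$ and $g\in\cC_\lambda$,
$$\la\pi(g)v_0,v_0\ra\geq C^{-1}e^{-C|\lambda^c|}\,
q^{\la\sigma_L,\lambda\ra-\rho_\fg(\lambda)/2}.$$
\end{prop}

\begin{pf}
Let $v_1\neq0$ be a nonnegative, compactly supported, continuous
half-density. Choose $r$ so that $\|g\|^{-r}$ is integrable on $\cG$,
and put
$$v_0=\int_\cG\|g\|^{-r}\pi(g)v_1\,dg .$$
This vector is $\cK$-invariant and is locally bounded below by positive
constants. By submultiplicativity,
$\pi(\gamma)v_0\geq\|\gamma\|^{-r}v_0$. So the coefficient
$c(g)=\la\pi(g)v_0,v_0\ra$ satisfies
\begin{equation}\label{eq:harnack}
c(\gamma g\gamma')\geq\|\gamma\|^{-r}\|\gamma'\|^{-r}c(g).
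\end{equation}

Let $T_L$ be the identity component of $T\cap[L,L]$. The set $\cX$ is
Zariski dense in $G/H$, so it contains a point $x$ of the open set
$P^uZ$ of Lemma~\ref{lem:LST}. The isotropy group of $x$ in $P^uT_L$ is
a $P^u$-conjugate of $T_L$. It is defined over $F$, and hence is
conjugate to $T_L$ under $P^u(F)$ \cite[\S19]{Bo}. After translating
$x$, we may assume that it is fixed by $T_L$. By Lemma~\ref{lem:LST},
the nonzero weights of $T_L$ on the tangent space at $x$ are those of
$\fp^u$.

Let $\mathfrak e$ be a $T_L$-stable complement of the isotropy algebra
of $x$ in $\fg$, defined over $F$. Let $\cB$ be a small box in a weight
basis of $\mathfrak e(F)$. Then $y\mapsto\exp(y)x$ is a chart of $\cX$
on $\cB$. For $\lambda'\in\Xi_*(T_L)$, the element $a=a_{\lambda'}$ acts
in this chart by $\Ad(a)$ on $\cB\cap\Ad(a)^{-1}\cB$. Hence
$$c(a)\geq C^{-1}|\det\Ad(a)_{|\mathfrak e}|^{1/2}\,
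\vol(\cB\cap\Ad(a)^{-1}\cB)\geq C^{-1}q^{-\rho_{\fp^u}(\lambda')}.$$
Moreover,
$$-\rho_{\fp^u}(\lambda')
=\tfrac12\big(\rho_\fl(\lambda')-\rho_\fg(\lambda')\big)
\geq\la\sigma_L,\lambda'\ra-\tfrac12\rho_\fg(\lambda').$$
Finally, for any $\lambda\in\Xi_*(T)$ there is $\lambda'\in\Xi_*(T_L)$
with $|\lambda-\lambda'|\leq|\lambda^c|+C$. We conclude by
\eqref{eq:harnack}.
\end{pf}

\begin{thebibliography}{CHH}

\bibitem[BK1]{BK1} Y.~Benoist and T.~Kobayashi, Tempered reductive
homogeneous spaces, \emph{J. Eur. Math. Soc.} 17 (2015).

\bibitem[BK2]{BK2} Y.~Benoist and T.~Kobayashi, Tempered homogeneous
spaces II, in \emph{Dynamics, Geometry, Number Theory}, University of
Chicago Press, 2022.

\bibitem[BK3]{BK3} Y.~Benoist and T.~Kobayashi, Tempered homogeneous
spaces III, \emph{J. Lie Theory} 31 (2021).

\bibitem[BK4]{BK4} Y.~Benoist and T.~Kobayashi, Tempered homogeneous
spaces IV, \emph{J. Inst. Math. Jussieu} 22 (2023).

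\bibitem[BL]{BL} Y.~Benoist and S.~Liang, On the rate of exponential
decay of coefficients on homogeneous spaces, preprint.

\bibitem[Bl]{Bl} R.~J.~Blattner, Positive definite measures,
\emph{Proc. Amer. Math. Soc.} 14 (1963).

\bibitem[Bo]{Bo} A.~Borel, \emph{Linear Algebraic Groups}, second
edition, Springer, 1991.

\bibitem[BT]{BT} A.~Borel and J.~Tits, \'El\'ements unipotents et
sous-groupes paraboliques de groupes r\'eductifs I, \emph{Invent.
Math.} 12 (1971).

\bibitem[Br]{Br} G.~E.~Bredon, \emph{Introduction to Compact
Transformation Groups}, Academic Press, 1972.

\bibitem[BLV]{BLV} M.~Brion, D.~Luna and Th.~Vust, Espaces homog\`enes
sph\'eriques, \emph{Invent. Math.} 84 (1986).

\bibitem[CHH]{CHH} M.~Cowling, U.~Haagerup and R.~Howe, Almost $L^2$
matrix coefficients, \emph{J. Reine Angew. Math.} 387 (1988).

\bibitem[GV]{GV} R.~Gangolli and V.~S.~Varadarajan, \emph{Harmonic
Analysis of Spherical Functions on Real Reductive Groups}, Springer,
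1988.

\bibitem[HO]{HO} B.~Harris and Y.~Oshima, On the asymptotic support of
Plancherel measures for homogeneous spaces, \emph{Duke Math. J.} 173
(2024).

\bibitem[K1]{K1} F.~Knop, Weylgruppe und Momentabbildung,
\emph{Invent. Math.} 99 (1990).

\bibitem[K2]{K2} F.~Knop, The asymptotic behavior of invariant
collective motion, \emph{Invent. Math.} 116 (1994).

\bibitem[Ma]{Ma} I.~G.~Macdonald, \emph{Spherical Functions on a Group
of $p$-adic Type}, Ramanujan Institute, Madras, 1971.

\bibitem[MR]{MR} P.-L.~Montagard and N.~Ressayre, Sur des faces du
LR-c\^one g\'en\'eralis\'e, arXiv preprint, June 2004.

\bibitem[Mo]{Mo} G.~D.~Mostow, Fully reducible subgroups of algebraic
groups, \emph{Amer. J. Math.} 78 (1956).

\bibitem[SV]{SV} Y.~Sakellaridis and A.~Venkatesh, \emph{Periods and
Harmonic Analysis on Spherical Varieties}, Ast\'erisque 396, 2017.

\bibitem[Sc]{Sc} G.~W.~Schwarz, Lifting smooth homotopies of orbit
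spaces, \emph{Publ. Math. IH\'ES} 51 (1980).

\bibitem[Ti]{Ti} D.~A.~Timashev, \emph{Homogeneous Spaces and
Equivariant Embeddings}, Springer, 2011.

\bibitem[Wa]{Wa} J.-L.~Waldspurger, La formule de Plancherel pour les
groupes $p$-adiques (d'apr\`es Harish-Chandra), \emph{J. Inst. Math.
Jussieu} 2 (2003).

\end{thebibliography}

\end{document}
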